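# Infinite-time blow-up for the energy-critical heat equation in three-dimensional domains: classification and existence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nonnegative, global, unbounded solutions of $u_t=\Delta u+u^5$ in a smooth bounded domain of $\mathbb R^3$, without any symmetry assumption. Every such solution resolves into bubbles of comparable height. The bubbles stay away from each other and from the boundary, and there is no residual steady state. The growth exponent exists and is determined by a Green matrix. In star-shaped domains the classification is complete. The blow-up sets are exactly the configurations whose Green matrix is positive semidefinite, and $\|u\|_\infty\sim Ce^{\gamma t}$ or $Ct$ according as the matrix is definite or singular.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a smooth bounded connected domain with first Dirichlet eigenvalue $\lambda_1$. Consider
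$$u_t=\Delta u+3u^5\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad 0\le u(0)\in L^\infty. \tag{1.1}$$
The factor 3 is a normalization. A *grow-up solution* is a classical solution that exists for all $t>0$ and is unbounded. The problem is to determine where such solutions concentrate and how fast they grow.

### Previous results

The question goes back to the threshold solutions of Ni, Sacks and Tavantzis [NST]. For radial threshold solutions in the unit ball, Galaktionov and King [GK] proved $\log\|u(t)\|_\infty\sim\pi^2t/4$.

Without symmetry, decompositions into a steady state plus bubbles are due to Suzuki [Su], Du [Du] and Ishiwata [Is]; see also Aryan [Ar]. They give neither rates nor locations.

In dimensions $n\ge5$, Cortázar, del Pino and Musso [CPM] constructed grow-up solutions at any configuration with positive definite Green matrix. The best nonradial result in dimension three is due to Ageno and del Pino [AP]. They construct a one-bubble solution with $\log\|u\|_\infty\sim\gamma(q)t$ at any point $q$ with $3\gamma(q)<\lambda_1$, where $\gamma(q)$ is defined below. They note that this condition fails near the boundary, may fail everywhere in thin domains, and obstructs multi-bubble constructions.

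On $\mathbb R^n$, Kim and Merle [KM] classify nonradial multi-bubble dynamics for $n\ge7$ under non-collision and nondegeneracy assumptions. T. Kim [Ki] excludes radial bubble towers for $n=3,4,5$. To my knowledge, no classification of nonradial grow-up solutions of (1.1) was known.

### New results

For $0\le\gamma<\lambda_1$ let $G_\gamma(x,y)=|x-y|^{-1}-H_\gamma(x,y)$ be the Dirichlet Green function, with $(-\Delta-\gamma)G_\gamma=4\pi\delta_y$. Let $\mathcal C_k$ be the set of $k$-tuples of distinct points of $\Omega$. For $q\in\mathcal C_k$ put
$$M_\gamma(q)_{jj}=H_\gamma(q_j,q_j),\qquad M_\gamma(q)_{ij}=-G_\gamma(q_i,q_j)\quad(i\ne j).$$
By Perron–Frobenius, the least eigenvalue $\rho_\gamma(q)$ is simple and is the only one with a positive eigenvector. We omit the subscript when $\gamma=0$.

The entries of $M_\gamma$ decrease strictly in $\gamma$, and the diagonal ones tend to $-\infty$ as $\gamma\uparrow\lambda_1$. So if $\rho(q)\ge0$, there is a unique $\gamma(q)\in[0,\lambda_1)$ with $\rho_{\gamma(q)}(q)=0$. Let $c(q)$ be the positive null vector of $M_{\gamma(q)}(q)$ for which
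$$\psi_q=\sum_jc_j(q)\,G_{\gamma(q)}(\cdot,q_j)$$
has unit $L^2$ norm. Finally, let
$$U_{\mu,\xi}(x)=\mu^{1/2}(\mu^2+|x-\xi|^2)^{-1/2},\qquad U=U_{1,0}.$$

**Theorem 1 (classification).** *Let $u$ be a grow-up solution. There are $k\ge1$, a compact set $K\subset\mathcal C_k$, and, for large $t$, parameters $\mu_j(t)\to0$ and $\xi(t)\in K$ such that*
$$\Big\|\nabla\Big(u-\sum_{j=1}^kU_{\mu_j,\xi_j}\Big)\Big\|_2\to0,\qquad \|u\|_\infty\sim\max_j\mu_j^{-1/2},\qquad \mu_j^{1/2}\asymp\|u\|_2 .$$
*The limit $\gamma=\lim t^{-1}\log\|u(t)\|_\infty$ exists. Every limit point $q$ of $\xi(t)$ satisfies $\rho(q)\ge0$ and $\gamma(q)=\gamma$. Moreover:*

*(a) If $\gamma>0$, then $\xi(t)$ has a limit $q$, and $\|u(t)\|_2\sim Ae^{-\gamma t}$ for some $A>0$.*

*(b) If $\gamma=0$ and some limit point $q$ has $\nabla\rho(q)\ne0$, then $\xi(t)\to q$ and*
$$\|u(t)\|_2\sim\big(\sqrt{32}\,|c(q)|^2\,|\nabla\rho(q)|\,t\big)^{-1}.$$

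*In both cases $u/\|u\|_2\to\psi_q$ in $L^2$ and $\mu_j^{1/2}\sim c_j(q)\|u\|_2$.*

**Theorem 2 (existence).** *Let $q\in\mathcal C_k$ satisfy either $\rho(q)>0$, or $\rho(q)=0$ and $\nabla\rho(q)\ne0$. Then there is a grow-up solution with $k$ bubbles and $\xi(t)\to q$.*

**Corollary 3.**

1. *In any domain, every point $q$ is the blow-up point of a one-bubble grow-up solution. Every one-bubble grow-up solution has an interior blow-up point $q$ and satisfies $\|u\|_\infty\sim Ce^{\gamma(q)t}$.*
2. *In any domain and for any $k\ge2$, every exponent $\gamma\in(0,\lambda_1)$ occurs.*
3. *If $\Omega$ is star-shaped, every grow-up solution satisfies (a) or (b). The blow-up configurations are exactly those with $\rho(q)\ge0$. The linear rate $\|u\|_\infty\sim Ct$ occurs for every $k\ge2$.*

One case is left without a sharp rate. In a domain that is not star-shaped, all limit points of $\xi(t)$ might be critical points of $\rho$ at level zero. Theorem 1 then gives the resolution and $\|u\|_\infty=e^{o(t)}$ only.

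### Method

We adapt the elliptic scheme of Wu and Yang [WY], which builds on Frank, König and Kovařík [FKK]. There one subtracts a Green function correction from the projected bubble and gains an order in the remainder. The blow-up law then follows from the vanishing of a Robin function and from Pohozaev identities.

Here the correction is $(-\Delta)^{-1}(-u_t)$. No critical potential is prescribed: the flow selects the constant potential $-\gamma$. We identify $\gamma$ as the limit of a nonlinear Dirichlet quotient, in the spirit of Agmon and Nirenberg [AN].

## 2. Elliptic estimates

### Notation and standard facts

Functions are extended by zero outside $\Omega$. We write $\|\cdot\|$ for the $L^2$ norm, $\langle v\rangle_B$ for the mean over $B$, $\delta$ for the distance to $\partial\Omega$, and $\mathcal G=(-\Delta)^{-1}$. Put
$$f=-\Delta u-3u^5,\quad w=\mathcal Gf,\quad D=\|f\|^2,\quad m=\|u\|^2,\quad e=\tfrac12|\nabla u|^2-\tfrac12u^6,\quad E=\int e.$$
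Then $\|w\|_{C^{1/2}}\lesssim\|f\|$, and $f=-u_t$ along (1.1). Set $E_*=E(U)=\int U^6=\pi^2/4$. Given parameters $(\mu_j,\xi_j)$, write
$$U_j=U_{\mu_j,\xi_j},\quad a_j=\mu_j^{1/2},\quad d_j=\delta(\xi_j),\quad \ell_{ij}=|\xi_i-\xi_j|+\mu_i+\mu_j .$$
We often drop the index of a sequence, and we pass to subsequences freely.

We use the following known results.

* **(S1)** The nonzero nonnegative $\dot H^1$ solutions of $-\Delta v=3v^5$ in $\mathbb R^3$ are the $U_{\mu,\xi}$ [CGS]. There are none in a half-space with zero boundary values [EL].
* **(S2)** The $\dot H^1$ kernel of $-\Delta-15U^4$ is spanned by $Z_0=\frac12U+y\cdot\nabla U$ and $Z_l=\partial_lU$, $l=1,2,3$. The associated quadratic form is nonnegative on $\{\int U^5v=0\}$ and vanishes there only on the kernel [BE].
* **(S3)** A bounded sequence in $\dot H^1(\mathbb R^3)$ has a profile decomposition [Ge]. The profiles are weak limits of asymptotically orthogonal rescalings, the remainder is small in $L^6$, and $\|\nabla\cdot\|^2$ and $\|\cdot\|_6^6$ decouple.
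* **(S4)** $G(x,y)\asymp\delta(x)\delta(y)|x-y|^{-1}(|x-y|+\delta(x)+\delta(y))^{-2}$ [Zh].
* **(S5)** Near a steady state $u_*$ in $H_0^1$, one has $|E(v)-E(u_*)|^{1-\vartheta}\lesssim\|E'(v)\|_{H^{-1}}$ for some $\vartheta\in(0,\frac12]$. This is the Łojasiewicz–Simon inequality [Ch]. It applies because $E$ is a polynomial on $H_0^1$ with Fredholm Hessian.

Fix a smooth radial cutoff $0\le\zeta\le1$, equal to 1 on $B_{1/2}$ and supported in $B_1$. Let $u^{\mu,\xi}(y)=\mu^{1/2}u(\xi+\mu y)$. Call $(\mu,\xi)$ a *bubble of $u$* if
$$\|u^{\mu,\xi}-U\|_{L^2(B_2)}\le\eta_0,\qquad\int(u^{\mu,\xi}-U)\,\zeta Z_l=0\quad(l=0,\dots,3).$$
The matrix $\int\zeta Z_lZ_{l'}$ is invertible. So, for a small fixed $\eta_0$, the implicit function theorem gives three facts.

* If $u_n^{\mu,\xi}\to U$ in $L^2(B_2)$, a unique change of the parameters by $o(\mu)$ produces a bubble.
* $(1,0)$ is a bubble of $U_{\nu,z}$ only if $(\nu,z)=(1,0)$.
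* Along (1.1), a bubble continues uniquely and smoothly while the first inequality is strict, and
$$|\dot\mu|+|\dot\xi|\lesssim\|f\|. \tag{2.1}$$

Every bubble also satisfies $\|u\|_\infty^{-2}\lesssim\mu\lesssim\|u\|$.

We need three elementary tools. First, suppose $-\Delta\phi=V\phi+g$, $\chi\phi\in H^1_0$, and $V$ is small in $L^{3/2}(\operatorname{supp}\chi)$. Testing with $\chi^2\phi$ gives
$$\|\nabla(\chi\phi)\|\lesssim\|\chi g\|_{6/5}+\|\phi\nabla\chi\|. \tag{2.2}$$
If $\chi$ contains a factor $\chi_0^3$, the resulting gradient term is handled by
$$\|\chi_0^2\phi\|\le\|\chi_0^3\phi\|_6^{3/5}\|\phi\|_{L^1(\operatorname{supp}\chi_0)}^{2/5}.$$

Second, if $u\ge0$ then $-\Delta u\ge f$. Hence for concentric balls in $\Omega$,
$$\langle u\rangle_{B_s}\le\langle u\rangle_{B_r}+Cs^{1/2}\|f\|\qquad(r\le s). \tag{2.3}$$

Third, let $\Psi=c/|y-y_0|+h$, where $h$ is harmonic on the support of a cutoff $\chi$ that equals 1 near $y_0$. Integrating by parts onto a small sphere gives
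$$\int\big(\nabla\Psi\otimes\nabla\Psi-\tfrac12|\nabla\Psi|^2I\big)\nabla\chi=4\pi c\,\nabla h(y_0). \tag{2.4}$$

### The regular part vanishes at a bubble

**Lemma 2.1.** *There is $\eta_1>0$ with the following property. Let $0\le u\in H^2(B_{4R}(\xi))$ have a bubble $(\mu,\xi)$, and put $\phi=u-U_{\mu,\xi}$. Suppose $\mu\le\eta_1R$ and $\|\phi\|_{L^6(B_{4R})}\le\eta_1$. Then for $\mu\le r\le R$,*
$$\|\phi\|_{L^6(B_r)}+\|\nabla\phi\|_{L^2(B_r)}+\|U_{\mu,\xi}^4\phi\|_{L^{6/5}(B_R)}\lesssim r\Big((r/R)^{1/4}\mu^{1/2}R^{-3/2}+\|f\|\Big).$$

*Proof.* The argument by contradiction follows the style of Chen and Lin [CL]. Scale to $R=1$, $\xi=0$. Then
$$-\Delta\phi=15U_{\mu,0}^4\phi+V\phi+f,\qquad\|V\|_{L^{3/2}(B_4)}\lesssim\eta_1 .$$
Put $A=\|\phi\|_{L^6(B_2)}$ and $\omega(r)=r^{5/4}A+r\|f\|$. We claim
$$\|\phi\|_{L^6(B_r)}\lesssim\omega(r)\qquad(\mu\le r\le2). \tag{2.5}$$

Otherwise there is a sequence with $\eta_1\to0$ along which the maximal ratio tends to infinity. It is attained at some $r_n$, and $r_n\to0$. Set $\nu=\mu/r_n\le1$ and $\phi_n=\phi^{r_n,0}/\|\phi\|_{L^6(B_{r_n})}$. Then
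$$\|\phi_n\|_{L^6(B_1)}=1,\qquad\|\phi_n\|_{L^6(B_s)}\le\max(s,s^{5/4})\quad(\nu\le s\le2/r_n),$$
and $-\Delta\phi_n=15U_{\nu,0}^4\phi_n+o(1)$ in $L^{6/5}_{\rm loc}$.

Suppose $\nu\to0$. Summing over dyadic annuli gives
$$\|U_{\nu,0}^4\phi_n\|_{L^{6/5}(B_s)}\lesssim\sum_l4^{-l}2^{5l/4}\nu\to0 .$$
So $\phi_n$ converges in $L^6_{\rm loc}$ to a nonzero harmonic function. The bound for large $s$ makes it constant, and the bound for small $s$ makes it zero. This is a contradiction.

Suppose instead $\nu\to\nu_0>0$. Again $\phi_n$ converges in $L^6_{\rm loc}$. After a dilation, the limit $\phi_0\ne0$ solves $-\Delta\phi_0=15U^4\phi_0$ with $|\phi_0|\lesssim(1+|y|)^{3/4}$. Subtracting the Newtonian potential of the right side shows that $\phi_0-b\in\dot H^1$ for a constant $b$. Testing with $Z_0$ gives $b\int15U^4Z_0=0$. This integral equals $-2\pi$, so $b=0$. Now (S2) and the orthogonality conditions give $\phi_0=0$. This proves (2.5).

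The same dyadic sum gives $\|U_{\mu,0}^4\phi\|_{L^{6/5}(B_2)}\lesssim\omega(\mu)$. Apply (2.2) with $\chi=\chi_0^3$, where $\chi_0=1$ on $B_2$ and is supported in $B_3$. Since $\mu$ is small, we get $A\lesssim\|\phi\|_{L^1(B_3)}+\|f\|$. By positivity, (2.3) and (2.5),
$$\|\phi\|_{L^1(B_3)}\lesssim\mu^{1/2}/r+r^{3/4}A+\|f\|.$$
Fixing $r$ small gives $A\lesssim\mu^{1/2}+\|f\|$. The gradient bound follows from (2.2) on $B_{2r}$. ∎

### Nearby bubbles force dissipation

Call $0\le u_n\in H^2\cap H_0^1$ a *bubbling sequence* if
$$u_n=u_*+\sum_{j=1}^kU_j+o(1)\quad\text{in }\dot H^1,$$
where $u_*\ge0$ is fixed, $k\ge0$, and the $(\mu_j,\xi_j)$ are bubbles of $u_n$ with
$$\xi_j\in\Omega,\qquad\mu_j=o(d_j),\qquad\min(\mu_i,\mu_j)=o(\ell_{ij})\quad(i\ne j). \tag{2.6}$$

**Lemma 2.2.** *If $i\ne j$ and $\ell:=\ell_{ij}=o(d_i)$ along a bubbling sequence, then $\mu_i+\mu_j\lesssim\ell^3D$.*

*Proof.* We start with a lower bound. Let $r=o(\delta(x_0))$. Let $J$ be a set of indices with $|\xi_l-x_0|+\mu_l=O(r)$, and put $a_J=\max_Ja_l$. By convexity and $\|U_l^4\|_{6/5}\lesssim a_l$, we have $u^5\ge\sum_JU_l^5-g$ with $\|g\|_1=o(a_J)$. Apply the Green operator of $B_{Lr}(x_0)$, for a large fixed $L$, and average. This gives
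$$\Big\langle u-\sum_JU_l\Big\rangle_{B_r(x_0)}\ge-\Big(\frac CL+o(1)\Big)\frac{a_J}r-C(Lr)^{1/2}\|f\|. \tag{2.7}$$

We now use a closest-pair argument, as in [LZ]. Among the indices with $|\xi_l-\xi_i|+\mu_l=O(\ell)$, choose $p\ne p'$ minimizing $s=\ell_{pp'}$, with $\mu_p\le\mu_{p'}$. Then $s\le\ell$ and $\mu_p=o(s)$.

Each $l\ne p$ has $\mu_l\ge s/4$ or $|\xi_l-\xi_p|\ge s/2$. Hence $U_l\lesssim s^{-1/2}$ on $B_{s/4}(\xi_p)$. So Lemma 2.1 applies to $p$ with $R$ a small fixed multiple of $s$. For small $\tau$ it gives
$$\langle u-U_p\rangle_{B_{\tau s}(\xi_p)}\lesssim\tau^{1/2}a_p/s+s^{1/2}\|f\|.$$
On this ball $U_{p'}\ge a_{p'}/(2s)$. Compare with (2.7) for $J=\{p,p'\}$, taking first $\tau$ small and then $L$ large. We obtain $a_{p'}\lesssim s^{3/2}\|f\|$.

Hence $\langle u\rangle_{B_{\tau s}(\xi_p)}\lesssim s^{1/2}\|f\|$. By (2.3), $\langle u\rangle_{B_\ell(\xi_p)}\lesssim\ell^{1/2}\|f\|$. Finally, (2.7) with $r=\ell$ and $J=\{i,j\}$ gives $\max(a_i,a_j)/\ell\lesssim\ell^{1/2}\|f\|$. ∎

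## 3. Decomposition at all large times

**Lemma 3.1.** *Let $u_n\ge0$ solve (1.1) on $[0,t_n]$ and be uniformly bounded in $H_0^1$. Suppose $\int_0^{t_n}D\to0$ and $f(0)\to0$ in $H^{-1}$. Along a subsequence,*
$$u_n(t_n)=u_*+\sum_{j=1}^kU_j+v_n,\qquad\|v_n\|_6\to0,$$
*where $u_*\ge0$ is a steady state and the $(\mu_j,\xi_j)$ are bubbles satisfying (2.6). At time $t_n$,*
$$\int u_n^6=E(u_*)+kE_*+o(1)=E(u_n)-\tfrac12\|\nabla v_n\|^2+o(1).$$
*Any bubble of $u_n(t_n)$ whose scale tends to zero is eventually one of these $k$.*

*Proof.* Let $v$ be a weak limit of $u_n(t_n)^{\mu,\xi}$. If $0\le t_n-t\le\mu^2$, then
$$\|(u_n(t_n)-u_n(t))^{\mu,\xi}\|^2\le\int_0^{t_n}D\to0.$$
If $t_n\ge\mu^2$, passing to the limit in the rescaled equation shows that $v$ is stationary. If $t_n<\mu^2$, then $v$ is also the weak limit of $u_n(0)^{\mu,\xi}$, so it is again stationary.

By (S1), each nonzero concentrating profile is some $U_{\nu,z}$, and its rescaled domains exhaust $\mathbb R^3$. There are finitely many such profiles, so (S3) gives the decomposition. The last assertion follows from the first two facts about bubbles. ∎

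From here to the end of Section 4, $u$ is a grow-up solution. We have
$$E'=-D,\qquad-\tfrac12m'=\int uf=2E-2\int u^6. \tag{3.1}$$
Since $\int u^6\ge cm^3$, global existence forces $cm^3\le E$. Thus $E\downarrow E_\infty\ge0$ and $\int_1^\infty D<\infty$.

Given $t_n\to\infty$, there are *good times* $s_n\in[t_n-1,t_n]$ with $D(s_n)\to0$. They satisfy $\|u(s_n)-u(t_n)\|\to0$, and $\int u(s_n)^6\to E_\infty$ by (3.1).

**Lemma 3.2.** *Every sequence $t_n\to\infty$ has a subsequence along which $u(t_n)$ is bubbling, with $u_*$ stationary and $E(u_*)+kE_*=E_\infty$.*

*Proof.* We use a quantization argument of the kind found in [Is]. Lemma 3.1 at good times shows that every $L^2$ limit point $u_*$ of $u(t)$ has $E(u_*)\in E_\infty+E_*\mathbb Z$.

Suppose $\int u^6\not\to E_\infty$. For some $\theta\in(0,E_*)$, each late good time is then followed by a first time at which $|\int u^6-E_\infty|=\theta$. Between these two times $u$ is bounded in $H_0^1$. Lemma 3.1 gives $\theta\in E_*\mathbb Z$, a contradiction.

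So $\int u^6\to E_\infty$ and $u$ is bounded in $H_0^1$. Lemma 3.1 now applies to every sequence and gives $\nabla v_n\to0$. ∎

In particular, at late times the $L^2(B_2)$ distance in the definition of a small bubble is $o(1)$. Such a bubble can therefore be *followed* forward and backward in time as long as its scale stays small. Distinct bubbles remain distinct.

**Lemma 3.3.** *Let $t_n\to\infty$ and let $u(t_n)$ be bubbling.*

*(i) $\mu_j=o(|\xi_i-\xi_j|)$ for all $i\ne j$.*

*(ii) If $\|u(t_n)\|_\infty\to\infty$, then $k\ge1$ and $\|u(t_n)\|_\infty\sim\max_j\mu_j^{-1/2}$.*

*Proof.* (i) Otherwise $\ell_{ij}\asymp\mu_j=o(d_j)$. By (2.1), the parameters of both bubbles change by $o(\mu_j)$ on $[t_n,t_n+\mu_j^2]$. At some time in this interval $\mu_j^2D\to0$. This contradicts Lemma 2.2.

(ii) Put $b(t)=\|u(t)\|_\infty^{-2}$. Starting at $t=t_n$, replace $t$ by some $s\in[t-b(t)^2,t]$ with $b(s)\le b(t)/2$ whenever this is possible. The process stops at a time $s_n\ge t_n-\frac43b(t_n)^2$. There $b(s_n)\le b(t_n)$, and $b\ge b(s_n)/2$ on $[s_n-b(s_n)^2,s_n]$.

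Rescale by $b(s_n)$ at a maximum point of $u(s_n)$. Parabolic estimates give a locally uniform limit with maximum 1 at the origin. This limit is a profile, so it equals $U$.

Following this bubble to time $t_n$ and using (2.1) gives $\min_j\mu_j\le(1+o(1))b(t_n)$. The reverse inequality follows from $u^{\mu_j,\xi_j}\to U$ in $L^2_{\rm loc}$. ∎

## 4. No boundary concentration, collisions or residual mass

### The motion of a bubble

Follow a bubble $(\mu,\xi)$ to which Lemma 2.1 applies with a radius $R(t)$, where $|\dot R|\lesssim\|f\|$. Set
$$\zeta_R=\zeta\Big(\frac{x-\xi}R\Big),\qquad\Lambda=\mu^{1/2}R^{-3/2}+\|f\|,\qquad\tilde\xi=\xi+\frac1{E_*}\int e\,(x-\xi)\,\zeta_R .$$
By radial symmetry,
$$|\tilde\xi-\xi|\lesssim R\big(\|\nabla\phi\|_{L^2(B_R)}+\|\phi\|_{L^6(B_R)}\big).$$
Lemma 2.1 gives $|\int e\zeta_R-E_*|\lesssim R\Lambda$. On the annulus $B_R\setminus B_{R/2}$ it bounds $\nabla u$ in $L^2$ and $u$ in $L^6$ by $C\min(1,R\Lambda)$.

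Insert $\chi=(x-\xi)\zeta_R$ in the local energy identity
$$\frac d{dt}\int e\chi=\int e\chi_t-\int f^2\chi+\int f\,\nabla u\cdot\nabla\chi .$$
With (2.1) and the bounds above, this yields
$$E_*\dot{\tilde\xi}=F+O(R\Lambda\|f\|),\qquad F:=\int f\zeta_R\nabla u. \tag{4.1}$$
Since $\operatorname{div}(\nabla u\otimes\nabla u-eI)=-f\nabla u$, we also have the Pohozaev identity
$$F=\int(\nabla u\otimes\nabla u-eI)\nabla\zeta_R=O(R\Lambda^2). \tag{4.2}$$

**Proposition 4.1.** *Along any bubbling sequence $u(t_n)$ with $t_n\to\infty$, the centres stay away from $\partial\Omega$ and from each other.*

*Proof.* We exclude two cases in turn.

* **Case A.** Some centres tend to the boundary. Put $\sigma=\sum d_j$, summed over these centres.
* **Case B.** At least two centres tend to one interior point. Put $\sigma=\sum_{i<j}|\xi_i-\xi_j|$, summed over these centres.

In either case choose the sequence so that the number of these centres is maximal. Let $\sigma_n=\sigma(t_n)$. Choose $T_n<t_n$ tending to infinity so slowly that $\sigma_n\|u(T_n)\|_\infty^2\to0$.

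Follow the chosen bubbles backward on the maximal interval $[\tau_n,t_n]\subset[T_n,t_n]$ on which $\sigma+\sum\mu_j\le3\sigma_n$. Along any sequence of times in these intervals, maximality keeps all other bubbles at a positive distance from them. From now on, indices refer only to the chosen bubbles. Put
$$R_j=\tfrac1{10}\min\Big(d_j,\ \min_{i\ne j}|\xi_i-\xi_j|\Big)\le\sigma .$$

By Lemmas 3.2 and 3.3(i), $\mu_j=o(R_j)$ and Lemma 2.1 applies with radius $R_j$. Also $\tilde\xi_j-\xi_j=o(R_j)$. These statements hold along every sequence of times, hence uniformly on $[\tau_n,t_n]$.

Define $\tilde\sigma$ as $\sigma$, with $\tilde\xi_j$ in place of $\xi_j$. Then $\tilde\sigma=(1+o(1))\sigma$. We claim that
$$\tilde\sigma'\ge-C\sigma D\quad\text{a.e. on }[\tau_n,t_n], \tag{4.3}$$
with $C$ independent of large $n$.

Granting this, $\int_{T_n}^\infty D\to0$ gives $\sigma\le(1+o(1))\sigma_n$ on the whole interval. Hence $\tau_n=T_n$. But then $\|u(T_n)\|_\infty^{-2}\lesssim\mu_j(T_n)\le3\sigma_n$, which contradicts the choice of $T_n$.

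Once Case A is excluded, (4.3) is immediate in Case B. Indeed, Lemma 2.2 gives $\Lambda_j^2\lesssim D$, so $|\dot{\tilde\xi}_j|\lesssim\sigma D$.

It remains to prove (4.3) in Case A. Suppose it fails along a sequence of times, with constants tending to infinity. Put $W=\max_j\mu_j/R_j^2$. By (4.1) and (4.2),
$$|\dot{\tilde\xi}_j|\lesssim\mu_j/R_j^2+\sigma D,$$
so $\sigma D=o(W)$. Call $j$ *dominant* if $\mu_j/R_j^2\gtrsim W$. Then
$$E_*\tilde\sigma'=\sum_{j\text{ dominant}}\nabla\delta(\tilde\xi_j)\cdot F_j+o(W). \tag{4.4}$$
A dominant $j$ has $\mu_j/R_j^3\gg D$, so $R_j\asymp d_j$ by Lemma 2.2.

*Rescaling.* Fix a dominant $j$ and put $d=d_j$. Use coordinates centred at the boundary point nearest to $\xi_j$, with inner normal $e_3$. Let $V_n(y)=W^{-1/2}u(dy)$. The rescaled domains tend to $\{y_3>0\}$, and
$$-\Delta V_n=3d^2u^4V_n+f_n,\qquad\|f_n\|^2=dD/W\to0.$$

By (S4), for $x'\in B_{d/2}(\xi_j)$, $z\in\Omega$ and fixed $L$,
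$$\langle G(\cdot,z)\rangle_{B_{Ld}(\xi_j)}\lesssim\frac{d\,\delta(z)}{(d+|z-\xi_j|)^3}\lesssim G(x',z).$$
Also $u-w=\mathcal G(3u^5)$ and $|w|\lesssim\delta^{1/2}\|f\|$. Hence
$$\langle u\rangle_{B_{Ld}(\xi_j)}\lesssim\langle u\rangle_{B_{R_j}(\xi_j)}+o(W^{1/2})\lesssim W^{1/2}.$$
So $V_n$ is bounded in $L^1_{\rm loc}(\mathbb R^3)$.

Now apply (2.2) with $\chi=\chi_0^3\prod_i(1-\zeta_i)$. Here $\zeta_i$ is the rescaled cutoff of $B_{R_i}(\xi_i)$, and $\chi_0$ is any fixed cutoff. On the support of $\chi$ the potential tends to zero in $L^{3/2}$. Each ball meeting $\operatorname{supp}\chi_0$ has $R_i\lesssim d$, and Lemma 2.1 gives
$$\|V_n\nabla\zeta_i\|\lesssim(dW)^{-1/2}R_i\Lambda_i\lesssim1 .$$
Thus $V_n\prod_i(1-\zeta_i)$ is bounded in $H^1_{\rm loc}(\mathbb R^3)$.

*The limit.* Let $\mathcal I$ be the set of $i$ with $|\xi_i-\xi_j|\lesssim d$ and $R_i\asymp d$. Their rescaled centres tend to distinct points $y^i$ of the open half-space. Put $c_i=\lim a_i/(dW^{1/2})$. The other rescaled balls shrink to points or escape to infinity.

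Use Lemma 2.1 inside the balls with $i\in\mathcal I$. We obtain a limit $V\ge0$ that vanishes for $y_3<0$ and satisfies
$$V-\sum_{\mathcal I}c_i|y-y^i|^{-1}\in H^1_{\rm loc}(\mathbb R^3).$$
This difference is harmonic in the half-space off a finite set, and that set is removable. By the maximum principle and the half-space Liouville theorem,
$$V=b\,y_3+\sum_{\mathcal I}c_i\Big(\frac1{|y-y^i|}-\frac1{|y-\bar y^i|}\Big),\qquad b\ge0,$$
where the bar denotes reflection across $\{y_3=0\}$.

*The force points inward.* Near $\operatorname{supp}\nabla\zeta_i$, for $i\in\mathcal I$, we have $\Delta V_n\to0$ in $L^{6/5}$. So the convergence there is strong in $H^1$. The $u^6$ term in (4.2) is $o(W)$, because $dW\to0$. By (2.4),
$$F_i/W\to4\pi c_i\nabla\big(V-c_i|y-y^i|^{-1}\big)(y^i).$$
The direct interactions cancel in pairs, so
$$\frac1{4\pi W}\sum_{\mathcal I}F_i\cdot e_3\to b\sum_{\mathcal I}c_i+\sum_{i,l\in\mathcal I}c_ic_l\frac{y^i_3+y^l_3}{|y^i-\bar y^l|^3}>0.$$
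As $j$ varies, the sets $\{i\in\mathcal I:c_i>0\}$ partition the dominant indices. So (4.4) gives $\tilde\sigma'>0$, a contradiction. ∎

**Proposition 4.2.** *We have $u(t)\to0$ in $L^2$, and $E_\infty=kE_*$ with $k\ge1$.*

*Proof.* Suppose $u_*\ne0$ is an $L^2$ limit point, and approach it along good times. Suppose a bubble were present. By Proposition 4.1, Lemma 2.1 would apply with a small fixed $R$. It would give $u_*=0$ on a ball, contrary to the strong maximum principle.

So $E(u_*)=E_\infty$. By Lemma 3.2, at late times $L^2$-closeness to $u_*$ now implies $H_0^1$-closeness. While $u$ stays close, (S5) gives
$$\|u_t\|\lesssim-\frac d{dt}(E-E_\infty)^\vartheta.$$
Hence $u$ is trapped near $u_*$ and converges to it in $H_0^1$. By Lemma 3.3(ii), $u$ is bounded, a contradiction.

Thus $u\to0$ in $L^2$. The same lemma excludes $k=0$. ∎

Since $\mu_j\lesssim\|u\|\to0$, the $k$ bubbles can be followed for all large $t$. Lemmas 3.2 and 3.3 and Proposition 4.1 now give the compact set $K$ and the first two displayed assertions of Theorem 1.

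## 5. The refined expansion

Fix a compact $K\subset\mathcal C_k$. Fix $R\le1$ so that the balls $B_{5R}(\xi_j)$ are disjoint and lie in $\Omega$ for all $\xi\in K$. Call $0\le u\in H^2\cap H^1_0$ *$\eta$-close* if it has $k$ bubbles with
$$\xi\in K,\qquad|a|+\Big\|\nabla\Big(u-\sum U_j\Big)\Big\|\le\eta .$$
Constants below do not depend on the small number $\eta$. Put
$$PU_j=\mathcal G(3U_j^5),\qquad\mathcal E=E-kE_*,\qquad\epsilon=|a|+\|f\|,\qquad\epsilon_1=|a|^{3/2}+\|f\|.$$
Write $w(\xi)=(w(\xi_j))_j$ and $F=(F_j)_j$.

**Proposition 5.1.** *If $u$ is $\eta$-close and $\eta$ is small, then*
$$u=\sum PU_j+w+v,\qquad\|\nabla v\|\lesssim\min(1,\epsilon^2\epsilon_1), \tag{5.1}$$
$$\Big\|u-\sum a_jG(\cdot,\xi_j)-w\Big\|\lesssim\epsilon^2,\qquad\epsilon^2\asymp m+D, \tag{5.2}$$
$$M(\xi)a=w(\xi)+O(\epsilon\epsilon_1), \tag{5.3}$$
$$F=-2\pi\nabla_\xi\big(a\cdot M(\xi)a\big)+O(\epsilon\epsilon_1),\qquad|\tilde\xi-\xi|\lesssim\min(\eta,\epsilon^2), \tag{5.4}$$
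$$2\mathcal E=\int uf+\mathcal R,\qquad|\mathcal R|\lesssim\epsilon^2\min(\epsilon,\eta). \tag{5.5}$$

*Proof.* Let $\phi_j=u-U_j$. Lemma 2.1 gives
$$\|\phi_j\|_{L^6(B_r(\xi_j))}\lesssim r^{5/4}a_j+r\|f\|,\qquad\|U_j^4\phi_j\|_{L^{6/5}(B_R(\xi_j))}\lesssim a_j^2\epsilon_1. \tag{5.6}$$
By (2.2), $u=O(\epsilon)$ in $H^1$ outside the balls $B_R(\xi_j)$. Therefore
$$\Big\|u^5-\sum U_j^5\Big\|_{6/5}\lesssim\min(1,\ |a|^2\epsilon_1+\epsilon^5).$$
Since $v=3\mathcal G(u^5-\sum U_j^5)$, this proves (5.1).

The maximum principle gives $PU_j=U_j-a_jH(\cdot,\xi_j)+O(a_j^5)$. Also $\|U_j-a_j|x-\xi_j|^{-1}\|\lesssim a_j^2$. This proves the first part of (5.2). The second part follows from the first; when $\|f\|\le|a|$, absorb the error $\epsilon^2\le4|a|^2$.

Estimate (5.3) is trivial if $\epsilon^2>R$. Otherwise, average (5.1) over $B_{\epsilon^2}(\xi_j)$ after subtracting $U_j$. The means of $\phi_j$, of $v$ and of $w-w(\xi_j)$ are all $O(\epsilon\epsilon_1)$. The remaining terms give $w(\xi_j)-(M(\xi)a)_j+O(|a|^5)$.

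On the annuli in (4.2), we have $\nabla u=\sum a_i\nabla G(\cdot,\xi_i)+O(\epsilon_1)$ in $L^2$. So (2.4) gives the formula for $F$. The bound on $\tilde\xi-\xi$ follows by expanding $e(U_j+\phi_j)$ and using $\||x-\xi_j|\nabla U_j\|_{L^2(B_R)}\lesssim a_j$.

Finally, (3.1) gives $\mathcal R=2(\int u^6-kE_*)$. By (5.6), this is $O(|a|^2\epsilon+\min(\epsilon,\eta)^6)$. ∎

**Lemma 5.2.** *Along an $\eta$-close solution there are functions $\hat a_j=(1+O(\eta))a_j$ such that, for $0\le t_1-t_0\le R^2$,*
$$|\hat a_j(t_1)-\hat a_j(t_0)|\lesssim(t_1-t_0)^{1/4}\Big(\int_{t_0}^{t_1}\epsilon^2\Big)^{1/2}.$$

*Proof.* Drop the index $j$. Let $\kappa_r$ be $\zeta((x-\xi)/r)$, normalized to have integral one. For $\mu\le r\le R$ put
$$g(r,t)=\int u\sqrt{\mu^2+|x-\xi|^2}\,\kappa_r=a+\int\phi\sqrt{\mu^2+|x-\xi|^2}\,\kappa_r .$$
Define $\hat a=g(\mu,t)$.

The first expression, (2.1) and $\langle u\rangle_{B_r}\lesssim r^{-1/2}$ give $|\partial_tg|\lesssim r^{-1/2}\|f\|$ and $|\partial_rg|\lesssim r^{-1/2}$. The second expression and (5.6) give $|\partial_rg|\lesssim r^{1/2}\epsilon$.

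Take $r(t)^2=\mu(t)^2+\min(t-t_0,t_1-t)$. Then $|\dot r|\le|\dot\mu|+1/(2r)$, so
$$\Big|\frac d{dt}g(r(t),t)\Big|\lesssim r^{-1/2}\epsilon\le\min(t-t_0,t_1-t)^{-1/4}\epsilon .$$
Integrate and use Cauchy–Schwarz. ∎

## 6. Proof of Theorem 1

### The Dirichlet quotient

For an $\eta$-close solution with $\mathcal E\ge0$, put $N=2\mathcal E/m$. By (3.1) and (5.5),
$$N'=-\frac2m\Big(D-N\int uf\Big)=-\frac2m\|f-Nu\|^2+\frac{2N\mathcal R}m,\qquad N'\le N^2-\frac Dm. \tag{6.1}$$
If $N\ge\alpha>0$, then $2\mathcal E\le\frac\alpha2m+\frac1{2\alpha}D+C\eta(m+D)$ and $m\le2\mathcal E/\alpha$. So
$$D\ge(2\alpha-C_\alpha\eta)\,\mathcal E. \tag{6.2}$$

Suppose $\alpha\le N\le\beta$ on $[t_1,t_2]$, with $\eta$ small depending on $\alpha$. By (6.2), $m\lesssim\mathcal E(t_1)e^{-\alpha(t-t_1)}$. Where $D\ge N^2m$ we have $N'\le0$. Elsewhere $\epsilon^2\lesssim m$, so $N'\lesssim m^{1/2}$. Hence
$$N(t_2)-N(t_1)\le C_{\alpha,\beta}\,\mathcal E(t_1)^{1/2}. \tag{6.3}$$

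For a grow-up solution, $\eta\to0$ and $\mathcal E\downarrow0$. By (6.3), $N$ cannot cross any interval $[\alpha,\beta]$ upward at late times. So $N$ has a limit $\gamma\in[0,\infty]$.

Let $\varphi_1>0$ be the first eigenfunction. Then $\int u\varphi_1\gtrsim e^{-\lambda_1t}$. If $\gamma>\lambda_1$, (6.2) would make $m$ decay faster than this allows. Thus $\gamma\le\lambda_1$.

The inequality in (6.1) now gives $\int_t^{t+1}D/m\lesssim1$, so $\int_t^{t+1}|\mathcal R|/m\to0$. The identity in (6.1) then gives
$$\int_t^{t+1}\frac{\|f-\gamma u\|^2}m\to0. \tag{6.4}$$
Consequently, uniformly for $0\le s\le1$,
$$\frac{m(t+s)}{m(t)}\to e^{-2\gamma s},\qquad\Big\|\frac{u}{\sqrt m}(t+s)-\frac u{\sqrt m}(t)\Big\|\to0,\qquad\int_t^{t+1}\epsilon^2\lesssim m(t). \tag{6.5}$$

### The limiting profile

Let $t_n\to\infty$ with $\xi(t_n)\to q$. By (6.4) there are times $s_n\ge t_n$ with $s_n-t_n\to0$ at which $\|f-\gamma u\|=o(\sqrt m)$. At these times $\epsilon\lesssim\sqrt m$.

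By (5.2) and (5.3), along a subsequence $a/\sqrt m\to c\ge0$ and $u/\sqrt m\to\psi\ge0$ in $L^2$, where
$$\|\psi\|=1,\qquad\psi=\sum c_jG(\cdot,q_j)+\gamma\mathcal G\psi,\qquad M(q)c=\gamma(\mathcal G\psi)(q). \tag{6.6}$$

If some $c_j=0$, the $j$-th equation has a nonpositive left side and a nonnegative right side. This forces $c=0$ and $\gamma\psi=0$, hence $\psi=0$. So every $c_j$ is positive.

Testing with $\varphi_1$ gives
$$(\lambda_1-\gamma)\int\psi\varphi_1=4\pi\sum c_j\varphi_1(q_j)>0 .$$
Thus $\gamma<\lambda_1$ and $\psi=\sum c_jG_\gamma(\cdot,q_j)$. The last equation in (6.6) says that the regular part of $\psi$ vanishes at each pole, that is, $M_\gamma(q)c=0$. Since $c>0$, we get $\rho_\gamma(q)=0$. Therefore $\rho(q)\ge0$, $\gamma=\gamma(q)$, $c=c(q)$ and $\psi=\psi_q$.

Lemma 5.2 and (6.5) transfer these limits from $s_n$ to $t_n$:
$$\xi(t_n)\to q\quad\Longrightarrow\quad\frac a{\sqrt m}(t_n)\to c(q),\qquad\frac u{\sqrt m}(t_n)\to\psi_q. \tag{6.7}$$
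Hence $a_j\asymp\sqrt m$ and $\|u\|_\infty\asymp m^{-1/2}$. By (6.5), $t^{-1}\log\|u\|_\infty\to\gamma$. It remains to prove (a) and (b).

### Proof of (a)

By (6.5), $m\lesssim e^{-\gamma t}$. By (2.1), $\xi(t)$ then has a limit $q$, with $|\xi-q|\lesssim e^{-\gamma t/2}$.

Let $Y=\int u\psi_q$, so that $Y\sim\sqrt m$. From (6.6) and (5.2),
$$-Y'=4\pi\,c\cdot w(q)+\gamma\int w\psi_q,\qquad\gamma Y=4\pi\gamma\,a\cdot(\mathcal G\psi_q)(\xi)+\gamma\int w\psi_q+O(\epsilon^2).$$
By (5.3) and (6.6), the first term on each right side equals $4\pi\,c\cdot M(q)a+O(\epsilon^2+\epsilon|\xi-q|^{1/2})$. So
$$|(\log Y)'+\gamma|\lesssim\big(\epsilon^2+\epsilon|\xi-q|^{1/2}\big)/\sqrt m .$$
By (6.5) the right side is integrable at infinity. Hence $e^{\gamma t}Y$ has a finite positive limit.

### Proof of (b)

Now $\rho(\tilde\xi(t))\to0$. By (6.4), $\int_t^{t+1}\epsilon\epsilon_1=o(m(t))$. By (6.7), $a/|a|$ approaches the positive unit eigenvector of $M(\xi)$. So (4.1) and (5.4) give
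$$\dot{\tilde\xi}=-\frac8\pi|a|^2\nabla\rho(\tilde\xi)+o(m)+O(\epsilon\epsilon_1).$$
While $\tilde\xi(t)$ is near $q$, it follows that
$$\rho(\tilde\xi(t))-\rho(\tilde\xi(t+1))\sim\frac8\pi\int_t^{t+1}|a|^2|\nabla\rho(\tilde\xi)|^2\gtrsim\int_t^{t+1}|\dot{\tilde\xi}|.$$
Since $\rho(\tilde\xi(t))\to0$, the curve is trapped near $q$ and converges to it. Summing over unit intervals gives
$$J(t):=\int_t^\infty|a|^2<\infty,\qquad\rho(\tilde\xi(t))\sim\kappa J(t),\qquad\kappa=\frac8\pi|\nabla\rho(q)|^2 .$$

Next we claim
$$\int uf=4\pi\rho(\tilde\xi)|a|^2+O(D+m^{7/4}). \tag{6.8}$$
This is trivial if $D\ge1$. Otherwise $\epsilon^2\epsilon_1\lesssim D+m^{7/4}$, and (5.2) and (5.3) give
$$\int uf=4\pi\,a\cdot M(\xi)a+O(D+m^{7/4}).$$
The other eigenvalues of $M(\xi)$ are bounded away from zero. So $a\cdot Ma=\rho(\xi)|a|^2+O(|Ma|^2)$. Now (5.3) and (5.4) give (6.8).

Put $\bar m(t)=\sup_{s\ge t}m(s)$. Integrating $-m'=2\int uf$ from $t$ to $\infty$ gives
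$$m=(4\pi\kappa+o(1))J^2+O(\mathcal E+J\bar m^{3/4}).$$
Here $\mathcal E=o(m)$, because $N\to0$. Taking suprema gives $\bar m\lesssim J^2$, and then $m\sim4\pi\kappa J^2$.

Thus $J'\sim-4\pi\kappa|c(q)|^2J^2$, so $J\sim(4\pi\kappa|c(q)|^2t)^{-1}$. Since $4\pi\kappa=32|\nabla\rho(q)|^2$, this is (b). ∎

## 7. Proof of Theorem 2

### Step 1: a gradient inequality

Related inequalities for the Yamabe functional are proved in [JXZ].

By the hypothesis on $q$, there is a small closed cube $K\subset\mathcal C_k$ centred at $q$ on which
$$|a|^2\lesssim|a||M(\xi)a|+|\nabla_\xi(a\cdot M(\xi)a)|.$$
By its definition, $|F|\lesssim\|f\|$. So (5.3)–(5.5) give, for $\eta$-close functions,
$$|a|^2\lesssim\|f\|,\qquad|\mathcal E|\lesssim D^{3/4}. \tag{7.1}$$
Both bounds are trivial when $\|f\|\ge1$.

Along an $\eta$-close solution with $\mathcal E>0$ on $[0,T)$, it follows that
$$\int_t^T\|f\|\lesssim\mathcal E(t)^{1/3}\lesssim1/t. \tag{7.2}$$

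### Step 2: initial data and trapping

Let $K'$ be the cube concentric with $K$ and half as large. For small $\theta>0$ take
$$u(0)=\sum_j(1+\alpha_j)PU_{\theta^2,z_j},\qquad|\alpha_j|\le\theta^{1/2},\quad z\in K'.$$
Below, $o(1)$ refers to $\theta\to0$ and is uniform in $(\alpha,z)$.

These data are positive and $o(1)$-close. They satisfy $a_j\sim\theta$, $\xi=z+o(1)$, $m\asymp\theta^2$, and $f\to0$ in $H^{-1}$. Also
$$\mathcal E(0)=E_*\sum_j\Big[\tfrac32(1+\alpha_j)^2-\tfrac12(1+\alpha_j)^6-1\Big]+O(\theta^2)\le-E_*|\alpha|^2+C\theta^2. \tag{7.3}$$
Let $T_e$ be the supremum of the times up to which the solution exists and $\mathcal E>0$. Put $T_e=0$ if $\mathcal E(0)\le0$.

Fix a small $\eta$. As long as the solution stays $\eta$-close and $t\le T_e$, (7.2) and (2.1) show that $|a|$, $|\xi-z|$ and $\|u\|$ are $o(1)$.

Apply Lemma 3.1 at any such times. It gives $u_*=0$ and at least $k$ bubbles. Since $E=kE_*+o(1)$, there are exactly $k$, and $\nabla v_n\to0$. By continuity, the solution stays $o(1)$-close up to $T_e$, with $\xi=z+o(1)$.

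### Step 3: no blow-up while $\mathcal E>0$

We have $N(0)\lesssim1$, so (6.3) gives $N\lesssim1$ on $[0,T_e)$. By (6.1), $\int D/m\lesssim1$ on subintervals of length at most one. Hence $m$ changes by a bounded factor on them.

We claim that $a_j\gtrsim\sqrt m$ on $[0,T_e)$ for small $\theta$. Otherwise $a_j(t_n)=o(m(t_n)^{1/2})$ along a sequence with $\theta\to0$. Lemma 5.2 excludes $t_n\to0$, so $t_n\ge s_0$ for some small $s_0>0$.

Divide $u$, $a$ and $w$ at time $t_n+s$ by $m(t_n)^{1/2}$, for $s\in[-s_0,0]$. Along a subsequence:

* the centres tend to a constant $p\in K$;
* the amplitudes converge uniformly to a continuous $\bar a$, by Lemma 5.2, and $\bar a_j(0)=0$;
* the normalized $u$ and $w$ have weak limits $\bar u\in H^1_sL^2_x$ and $\bar w\in L^2_sH^2_x$.

The normalized errors in (5.2) and (5.3) tend to zero in $L^1_s$. So
$$\bar u=\sum\bar a_iG(\cdot,p_i)+\bar w\ge0,\qquad\bar u_s=\Delta\bar w,\qquad M(p)\bar a=\bar w(p).$$
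Moreover $\bar u\not\equiv0$, since (5.2) gives $L^2$ compactness at times where $\epsilon\lesssim\sqrt m$.

Let $X(r,s)$ be $r$ times the mean of $\bar u(s)$ on $\partial B_r(p_j)$. For a.e. $s$ we have $X\in H^2(0,R)$ and $X=\bar a_j(s)+O(r^{3/2})$. Also $X_s=X_{rr}$.

So the even extension of $X$ is a nonnegative solution of the one-dimensional heat equation, and $X(0,0)=0$. The strong maximum principle gives $X\equiv0$. Since $\bar u$ solves the heat equation away from the poles, it then gives $\bar u\equiv0$. This contradiction proves the claim.

Thus the scales are bounded below on bounded subsets of $[0,T_e)$. Testing (1.1) with $u^7$ gives
$$\frac18\frac d{dt}\int u^8+\frac7{16}\|\nabla u^4\|^2\le C\max_j\mu_j^{-2}\int u^8+o(1)\|\nabla u^4\|^2 .$$
So $\|u\|_8$ stays bounded there. Since $8>6$, the solution continues [QS, §15].

Hence either $T_e=\infty$, or the solution exists beyond $T_e$ and $\mathcal E(T_e)\le0$. By (7.1), $\mathcal E$ is strictly decreasing. Therefore, for each finite $T$, the time $\min(T,T_e)$ depends continuously on $(\alpha,z)$. So do the solution and its bubbles at that time.

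### Step 4: the unstable coordinates

Put $\beta_j=\int_{B_R(\xi_j)}u^6-E_*$. We claim that an $o(1)$-close function with $\beta=0$ satisfies
$$\mathcal E\ge2\pi\rho(\xi)|a|^2-C|a|^4. \tag{7.4}$$

Write $u=\Sigma+v$ with $\Sigma=\sum PU_j$. The expansion of $PU_j$ and $\int U_j^5=\frac{4\pi}3a_j$ give
$$E(\Sigma)=kE_*+2\pi\,a\cdot M(\xi)a+O(|a|^4),\qquad\|E'(\Sigma)\|_{H^{-1}}\lesssim|a|^2 .$$
The conditions $\beta=0$ and the orthogonality conditions give
$$\int U_j^5v=O(|a|^2+\|\nabla v\|^2),\qquad\int v^{\mu_j,\xi_j}\zeta Z_l=O(|a|^2).$$

The form $\|\nabla v\|^2-15\sum\int U_j^4v^2$ becomes uniformly coercive after adding a large multiple of the squares of these functionals. Indeed, suppose a normalized sequence violated this. The weak limits $v^j$ of its $k$ rescalings would satisfy all the orthogonality conditions, together with
$$\sum\|\nabla v^j\|^2\le1\le15\sum\int U^4(v^j)^2.$$
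This contradicts (S2).

Taylor expansion now gives
$$E(u)\ge E(\Sigma)-C|a|^2\|\nabla v\|+c\|\nabla v\|^2-C|a|^4,$$
which proves (7.4).

### Step 5: shooting

Fix $\theta$ small. For $T>0$ define the continuous map
$$\Phi_T(\alpha,z)=\big(\beta,\ \xi-q-|a|^{1/2}\nabla\rho(q)\big)\Big|_{t=\min(T,T_e)}.$$
On the face $\alpha_j=\pm\theta^{1/2}$, (7.3) gives $T_e=0$. There
$$\beta_j=E_*\big((1+\alpha_j)^6-1\big)+O(\theta^2)$$
has the sign of $\alpha_j$. On the faces of $K'$, the corresponding component of $\Phi_T$ has the sign of that component of $z-q$, by Step 2. The Poincaré–Miranda theorem therefore gives a zero of $\Phi_T$.

At this zero $\rho(\xi)\gtrsim|a|^{1/2}$. By (7.4), $\mathcal E\gtrsim|a|^{5/2}>0$, so $T_e>T$. By (7.2), $|a(T)|\to0$ as $T\to\infty$, and
$$|\xi(t)-q|\lesssim1/t+|a(T)|^{1/2}\qquad(0<t\le T).$$

Take a limit point of these zeros as $T\to\infty$. The corresponding solution has $T_e=\infty$, $\mathcal E\to0$ and $\xi(t)\to q$. By (7.1), $a\to0$ along good times, so the solution is unbounded. ∎

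## 8. Proof of Corollary 3

For $k=1$ we have $\rho(q)=H(q,q)>0$. So Theorems 1 and 2 give part 1.

Let $k\ge2$ and $0\le\gamma<\lambda_1$. Then $\rho_\gamma\to+\infty$ as the points approach distinct boundary points. Also $\rho_\gamma\to-\infty$ as two points collide in the interior. Since $\mathcal C_k$ is connected, $\rho_\gamma$ has a zero. For $\gamma>0$ this gives part 2.

For part 3 it remains to show that $\rho(q)=0$ and $\nabla\rho(q)=0$ cannot both hold when $\Omega$ is star-shaped, say about the origin. If they did, the regular part of $\psi=\psi_q$ and its gradient would vanish at each pole. That is,
$$\psi=c_j|x-q_j|^{-1}+O(|x-q_j|^2)\quad\text{near }q_j .$$
The field
$$\big(x\cdot\nabla\psi+\tfrac12\psi\big)\nabla\psi-\tfrac12|\nabla\psi|^2x$$
is divergence free away from the poles, and it would have zero flux around each of them. Hence $\int_{\partial\Omega}|\nabla\psi|^2\,x\cdot\nu=0$, where $\nu$ is the outer normal. This contradicts Hopf's lemma, since $x\cdot\nu$ is nonnegative and not identically zero. ∎

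## References

[AN] S. Agmon, L. Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, *Comm. Pure Appl. Math.* 20 (1967).

[AP] G. Ageno, M. del Pino, Infinite time blow-up for the three dimensional energy critical heat equation in bounded domains, arXiv:2301.10442.

[Ar] S. Aryan, Continuous-in-time bubbling for the energy-critical heat flow, arXiv:2512.18840.

[BE] G. Bianchi, H. Egnell, A note on the Sobolev inequality, *J. Funct. Anal.* 100 (1991).

[CGS] L. Caffarelli, B. Gidas, J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, *Comm. Pure Appl. Math.* 42 (1989).

[Ch] R. Chill, On the Łojasiewicz–Simon gradient inequality, *J. Funct. Anal.* 201 (2003).

[CL] C.-C. Chen, C.-S. Lin, Estimate of the conformal scalar curvature equation via the method of moving planes II, *J. Differential Geom.* 49 (1998).

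[CPM] C. Cortázar, M. del Pino, M. Musso, Green's function and infinite-time bubbling in the critical nonlinear heat equation, *J. Eur. Math. Soc.* 22 (2020).

[Du] S.-Z. Du, On partial regularity of the borderline solution of semilinear parabolic equation with critical growth, *Adv. Differential Equations* 18 (2013).

[EL] M. Esteban, P.-L. Lions, Existence and non-existence results for semilinear elliptic problems in unbounded domains, *Proc. Roy. Soc. Edinburgh A* 93 (1982).

[FKK] R. Frank, T. König, H. Kovařík, Blow-up of solutions of critical elliptic equations in three dimensions, *Anal. PDE* 17 (2024).

[Ge] P. Gérard, Description du défaut de compacité de l'injection de Sobolev, *ESAIM Control Optim. Calc. Var.* 3 (1998).

[GK] V. Galaktionov, J. King, Composite structure of global unbounded solutions of nonlinear heat equations with critical Sobolev exponents, *J. Differential Equations* 189 (2003).

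[Is] M. Ishiwata, On a potential-well type result and global bounds of solutions for semilinear parabolic equation involving critical Sobolev exponent, *RIMS Kôkyûroku* 2082.

[JXZ] T. Jin, J. Xiong, N. Zhou, Łojasiewicz–Simon inequalities near bubbling configurations for the Yamabe functional on bounded domains, arXiv:2608.30173.

[Ki] T. Kim, No bubble trees for the 1-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions, arXiv:2608.22447.

[KM] K. Kim, F. Merle, Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation, arXiv:2601.12517.

[LZ] Y. Y. Li, M. Zhu, Yamabe type equations on three dimensional Riemannian manifolds, *Commun. Contemp. Math.* 1 (1999).

[NST] W.-M. Ni, P. Sacks, J. Tavantzis, On the asymptotic behavior of solutions of certain quasilinear parabolic equations, *J. Differential Equations* 54 (1984).

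[QS] P. Quittner, P. Souplet, *Superlinear Parabolic Problems*, 2nd ed., Birkhäuser, 2019.

[Su] T. Suzuki, Semilinear parabolic equation on bounded domain with critical Sobolev exponent, *Indiana Univ. Math. J.* 57 (2008).

[WY] Y. Wu, M. Yang, Blow-up asymptotics for a critical Hartree-type Brézis–Nirenberg problem in dimension three, arXiv:2607.25759.

[Zh] Z. Zhao, Green function for Schrödinger operator and conditioned Feynman–Kac gauge, *J. Math. Anal. Appl.* 116 (1986).
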